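\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Cc}{\mathbb C}
\newcommand{\s}{\mathbb S}
\newcommand{\h}{\mathbb H}
\newcommand{\Ric}{\overline{\operatorname{Ric}}}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ord}{ord}

\title[Biharmonic Hypersurfaces in Product Spaces and Spheres]{Constancy of the Mean Curvature of Biharmonic Hypersurfaces in Product Spaces and Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

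\begin{document}

\begin{abstract}
We prove that every complete biharmonic hypersurface in $\h^m\times\R$ is minimal, and that every complete proper biharmonic hypersurface in $\s^m\times\R$ is a cylinder with constant mean curvature. No bound on the mean curvature or on the Ricci curvature is assumed. The proof has two ingredients. The first is a curvature estimate for biharmonic hypersurfaces in manifolds of bounded geometry. The second is the hypersurface case of the Balmu\c{s}--Montaldo--Oniciuc conjecture: we show that every biharmonic hypersurface of a sphere has constant mean curvature. Finally, we remove the completeness assumption when $m=2$ and when $\grad H$ is a principal direction.
\end{abstract}

\maketitle

\section{Introduction and statement of the results}

This paper is about biharmonic hypersurfaces of $L^m(\varepsilon)\times\R$, $m\ge2$, where $L^m(1)=\s^m$ and $L^m(-1)=\h^m$. An isometric immersion $\phi:M^m\hookrightarrow N^{m+1}$ is \emph{biharmonic} if it is a critical point of the bienergy $\frac12\int|\tau(\phi)|^2$. Minimal immersions have this property, and the remaining ones are called \emph{proper}. All our hypersurfaces are connected and have a unit normal field $\eta$. We denote by $A$ the shape operator and by $H$ the mean curvature, and we put $f=mH=\tr A$. Barred symbols refer to $N$.

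\begin{proposition}[\cite{Ou}]
A hypersurface is biharmonic if and only if
\begin{align}
A(\grad f)+\tfrac12 f\grad f&=f\,\Ric(\eta)^\top,\label{T}\\
-\Delta f&=\big(|A|^2-\Ric(\eta,\eta)\big)f.\label{N}
\end{align}
\end{proposition}

Solutions of \eqref{T} alone are called \emph{biconservative}. In $L^m(\varepsilon)\times\R$ we write $\partial_t=T+\cos\alpha\,\eta$, with $T$ tangent to $M$. Then
\[
\Ric(\eta)^\top=-(m-1)\varepsilon\cos\alpha\,T,\qquad \Ric(\eta,\eta)=(m-1)\varepsilon\sin^2\alpha .
\]
If $\cos\alpha\equiv0$, then $M$ is locally a cylinder $M^{m-1}\times\R$, and it is biharmonic exactly when $M^{m-1}$ is biharmonic in $L^m(\varepsilon)$.

A proper biharmonic hypersurface of $L^m(\varepsilon)\times\R$ is known to be a cylinder if it has constant mean curvature (CMC) \cite{OW,FOR,FMO} or constant angle \cite{BMOR}. Two recent results are the closest to ours. The first is due to Branding, Montaldo, Oniciuc and Ratto, the second to Fu, Hong and Yang.

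\begin{theorem}[\cite{BMOR}]\label{Th-BMOR}
A complete biharmonic hypersurface in $\h^m\times\R$ with bounded mean curvature and with Ricci curvature bounded from below is minimal.
\end{theorem}

\begin{theorem}[\cite{FHY}]\label{Th-FHY}
Every biharmonic hypersurface in a space form of non-positive curvature is minimal.
\end{theorem}

Our main result removes both bounds from Theorem~\ref{Th-BMOR} and also covers $\varepsilon=1$.

\begin{theorem}\label{Th-main}
Every complete biharmonic hypersurface $M^m$ in $L^m(\varepsilon)\times\R$ has constant mean curvature. More precisely:
\begin{itemize}
\item[{\rm (i)}] if $\varepsilon=-1$, then $M^m$ is minimal;
\item[{\rm (ii)}] if $\varepsilon=1$, then $M^m$ is minimal or it is a cylinder $M^{m-1}\times\R$ over a complete CMC hypersurface of $\s^m$ with $|A|^2=m-1$.
\end{itemize}
\end{theorem}

Conversely, all the hypersurfaces listed are biharmonic.

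The first ingredient of the proof is an a priori estimate. We say that $N$ has \emph{bounded geometry} if it is complete, its injectivity radius is positive and each $\bar\nabla^k\bar R$, $k\geq0$, is bounded. Homogeneous spaces are examples. For $x\in M$, let $d(x)\in(0,\infty]$ be the supremum of the radii of the compact intrinsic balls centred at $x$. Thus $d\equiv\infty$ when $M$ is complete.

\begin{theorem}\label{Th-estimate}
Let $N^{m+1}$ have bounded geometry. There is a constant $C=C(N)$ such that every biharmonic hypersurface of $N$ satisfies
\[
|\grad H|+|H|\,|A|\le C\,(1+d^{-2}).
\]
\end{theorem}

\begin{corollary}\label{Cor-Ric}
Let $N^{m+1}$ have bounded geometry and non-positive Ricci curvature. For each $c>0$ there is $R>0$ such that, on every biharmonic hypersurface of $N$, $|H|\le c$ wherever $d\ge R$. In particular, complete biharmonic hypersurfaces of $N$ are minimal.
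\end{corollary}

Earlier results of this kind need an extra hypothesis on $M$, such as integrability of $H^2$ \cite{NU} or properness of the immersion \cite{AM,Ma}. Completeness cannot be dropped in arbitrary negatively curved spaces, by the examples of Ou and Tang \cite{OT}. We show that bounded geometry cannot be dropped from Corollary~\ref{Cor-Ric}, even for complete hypersurfaces.

\begin{proposition}\label{Prop-example}
There is a complete metric on $\R^5$, with sectional curvature at most $-1/2$, for which $\R^4\times\{0\}$ is a complete proper biharmonic hypersurface with bounded mean curvature.
\end{proposition}

Theorem~\ref{Th-estimate} reduces Theorem~\ref{Th-main}~(ii) to cylinders, that is, to hypersurfaces of the sphere. Balmu\c{s}, Montaldo and Oniciuc \cite{BMO} conjectured that biharmonic submanifolds of spheres are CMC, and proved this for hypersurfaces with at most two distinct principal curvatures. Restrictions on a possible non-CMC hypersurface are obtained in \cite{FHY}. Our second ingredient settles the conjecture for hypersurfaces, with no global assumption.

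\begin{theorem}\label{Th-sphere}
Every biharmonic hypersurface of $\s^{n+1}$ has constant mean curvature.
\end{theorem}

Finally, we return to product spaces and drop completeness in two cases.

\begin{theorem}\label{Th-local}
Let $M^m$ be a biharmonic hypersurface in $L^m(\varepsilon)\times\R$. Assume that
\begin{itemize}
\item[{\rm (i)}] $\grad H$ is a principal direction wherever it is non-zero, or
\item[{\rm (ii)}] $m=2$.
\end{itemize}
Then $H$ is constant. Hence $M^m$ is minimal, or $\varepsilon=1$ and $M^m$ is locally a cylinder. In particular, every proper biharmonic surface in $L^2(\varepsilon)\times\R$ is an open part of $\s^1(1/\sqrt2)\times\R\subset\s^2\times\R$.
\end{theorem}

The last assertion was proved in \cite{OW} for CMC surfaces and in \cite{FMO} for surfaces of constant angle. Case (i) includes all rotation hypersurfaces. It also shows that none of the non-cylindrical proper biconservative hypersurfaces with $\grad H$ principal constructed in \cite{BMOR,Fe} is biharmonic. Theorem~\ref{Th-FHY} is used only in case (i), for cylinders with $\varepsilon=-1$ and $m\geq 3$.

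\begin{remark}
We expect $H$ to be constant on every biharmonic hypersurface of $L^m(\varepsilon)\times\R$, but we have not proved this. A counterexample would be incomplete, of dimension $m\ge3$, and $\grad H$ would not be a principal direction on it.
\end{remark}

Our conventions are $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$ and $\Delta=-\Div\grad$.

\section{Proofs of the results}

We start with some facts which will be used several times. For a graph, \eqref{N} is an elliptic equation of fourth order. Hence biharmonic hypersurfaces of real analytic manifolds are real analytic.

Next, we differentiate \eqref{T}. Write $f=\delta h$, where $\delta>0$ is a constant, and put
\[
V=\grad h,\quad B=\nabla V,\quad Y=BV,\quad \mu=A+\tfrac12fI,\quad \Pi=|V|^2I-V\otimes V .
\]
With $Z=\Ric(\eta)^\top$, equation \eqref{T} reads $\mu V=hZ$. Its derivative and the Codazzi equation give
\begin{equation}\label{dmu}
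\nabla_V\mu+\mu B=\tfrac\delta2\Pi+E,\qquad E(X)=\nabla_X(hZ)+\bar R(X,V)\eta .
\end{equation}
The skew-symmetric part of \eqref{dmu} is $\mu B-B\mu=E-E^t$. Therefore
\begin{equation}\label{muY}
\mu Y=U,\qquad U:=hBZ+(E-E^t)V.
\end{equation}
We differentiate \eqref{muY} along $V$ and use the transpose of \eqref{dmu}:
\begin{equation}\label{muY1}
\mu\nabla_VY+\tfrac\delta2\Pi Y=\nabla_VU+BU-E^tY .
\end{equation}
Taking the scalar product with $Y$, we obtain
\begin{equation}\label{wedge}
\tfrac\delta2|V\wedge Y|^2=\langle\nabla_VU+BU-E^tY,Y\rangle-\langle U,\nabla_VY\rangle .
\end{equation}
On an open set where $V\ne0$ and $V\wedge Y=0$, the integral curves of $V/|V|$ are geodesics.

In $L^m(\varepsilon)\times\R$ we put $u=\cos\alpha$. The following formulas can be found in \cite{FMO}:
\begin{equation}\label{product}
\begin{gathered}
T=\grad t,\qquad \nabla_XT=uAX,\qquad \grad u=-AT,\\
(\nabla_XA)X'-(\nabla_{X'}A)X=\varepsilon u\big(\langle X',T\rangle X-\langle X,T\rangle X'\big),\\
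\Delta u=\langle\grad f,T\rangle+\big(|A|^2+(m-1)\varepsilon(1-u^2)\big)u .
\end{gathered}
\end{equation}
Together with \eqref{T} and \eqref{N} they give the identity, observed in \cite{FMO},
\begin{equation}\label{harmonic}
\Delta(fu)=0 .
\end{equation}

\subsection{The curvature estimate: the proofs of Theorem~\ref{Th-estimate} and Corollary~\ref{Cor-Ric}}

In this subsection $(N,\bar g)$ has bounded geometry, $c_j\ge1$, and $M_j$ is a biharmonic hypersurface of $(N,c_j^2\bar g)$. Balls are intrinsic. We often omit the index $j$, and we pass to subsequences without comment. We put
\[
P=\big(|\grad f|^2+f^2|A|^2\big)^{1/2},
\]
and we note that $f^2\le\sqrt m\,P$.

\begin{lemma}\label{Lem-compact}
Write $f_j=\delta_jh_j$ with $0<\delta_j\le1$. Assume that $d(z_j)>r$ and that $|A|+|h|+|\grad h|\le C$ on $B(z_j,r)$. Then, in normal coordinates at $z_j$, a neighbourhood of $z_j$ in $M_j$ is a graph over a ball of fixed radius. Along a subsequence, the ambient metrics, the graphs and the functions $h_j$ converge smoothly.

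If $c_j\to\infty$ and $\delta_j\to0$, the limit is a minimal hypersurface of $\R^{m+1}$ on which $-\Delta h=|A|^2h$. In particular, the limit hypersurface and $h$ are analytic.
\end{lemma}

\begin{proof}
The bound on $A$ gives the graph representation, with a uniform $C^2$ bound. The mean curvature is uniformly Lipschitz, so the Schauder estimates bound the graphs in $C^{2,1/2}$. Then \eqref{N} is a linear equation for $h$ with coefficients bounded in $C^{0,1/2}$. Alternating between the two equations, we bound all derivatives on a smaller ball.
\end{proof}

\begin{lemma}\label{Lem-max}
Assume that $\Ric\le0$ or that $c_j\to\infty$. If $d(x_j)>R_j\to\infty$ and $P\le C$ on $B(x_j,R_j)$, then $f(x_j)\to0$.
\end{lemma}

\begin{proof}
Otherwise we may assume $f(x_j)\ge c>0$. Let $s_j(k)$ be the maximum of $f$ on $\bar B(x_j,k)$. It is non-decreasing in $k$ and uniformly bounded for $k<R_j$. So there are integers $0\le k_j\le R_j-2$ with $s_j(k_j+1)-s_j(k_j)\to0$. Let $z_j\in\bar B(x_j,k_j)$ realize $s_j(k_j)$. On a ball of fixed radius about $z_j$ we have $f\ge c/2$, hence $|A|\le2C/c$. In the limit given by Lemma~\ref{Lem-compact}, $f$ has a positive local maximum and $-\Delta f\ge|A|^2f\ge f^3/m$. This is impossible.
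\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th-estimate}]
We use the point selection familiar from the theory of minimal surfaces (see \cite{CS}). If the estimate fails, there are biharmonic hypersurfaces $M_j$ of $N$, points $p_j$ and radii $r_j<\min\{1,d(p_j)\}$ with $r_j^2P(p_j)\to\infty$. Let $x_j$ maximize $(r_j-\dist(\cdot,p_j))^2P$ on $\bar B(p_j,r_j)$, and multiply the metric by $c_j^2=P(x_j)\to\infty$. We obtain $R_j\to\infty$ such that $d(x_j)>R_j$ and
\begin{equation}\label{normal}
P(x_j)=1,\qquad P\le4\ \text{ on }B(x_j,R_j),\qquad P\le1+o(1)\ \text{ on }B(x_j,2).
\end{equation}
By Lemma~\ref{Lem-max},
\begin{equation}\label{fto0}
f\to0\quad\text{uniformly on }B(x_j,R_j/2).
\end{equation}
The difficulty is that \eqref{normal} gives no bound for $A$ near the zeros of $f$. Steps~3 to~5 below deal with this.

The \emph{blow-up of scale} $\ell=\ell_j\to0$ is obtained by multiplying the metric by $\ell^{-2}$ and putting $h=f/\ell$. In it,
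\begin{equation}\label{small}
\tr A=\delta h,\quad \delta=\ell^2,\qquad |\bar\nabla^k\bar R|\le C_k\,\varrho^{1+k/2},\quad \varrho=\ell^2/c_j^2=o(\delta).
\end{equation}
Put $\Lambda=|A|+|B|$. The quantities $|V|$, $|h||A|$ and $|h|\Lambda$ do not depend on the scale.

If $f(z_j)\ne0$, the \emph{natural blow-up at} $z_j$ is the one of scale $|f(z_j)|$. There $|h|\ge1/2$ and $|A|\le8$ on $B(z_j,1/8)$, so Lemma~\ref{Lem-compact} applies. For the same reason, the convergence continues along any path of bounded length on which $h$ stays away from zero.

\smallskip
\emph{Step 1: $|f||A|\to0$ uniformly on $B(x_j,2)$.}

Suppose that $|f||A|\ge2c>0$ at points $z'_j\in B(x_j,2)$. The function $G=f^2|A|^2+|f|$ is at most $17$ on $B(x_j,R_j/2)$. Let $z_j$ maximize $G-100R_j^{-1}\dist(\cdot,z'_j)$ on $\bar B(z'_j,R_j/4)$. Then $\dist(z_j,z'_j)<R_j/5$, $G(z_j)\ge4c^2$, and
\begin{equation}\label{almostmax}
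G\le G(z_j)+100R_j^{-1}\dist(\cdot,z_j)\quad\text{on }B(z_j,1).
\end{equation}
We pass to the natural blow-up at $z_j$, oriented so that $h(z_j)=1$. By \eqref{fto0} and the smooth convergence, $h|A|\ge c$ on a ball of fixed radius.

On this ball $AV=O(\delta)$, and $\nabla A$ is totally symmetric up to $O(\delta)$. Simons' identity \cite{Si} gives $-\frac12\Delta|A|^2=|\nabla A|^2-|A|^4+O(\delta)$. Let $\mathcal L=-\Delta+2h^{-1}\nabla_V$ and $\Sigma_{ikl}=V_iA_{kl}+V_kA_{il}+V_lA_{ik}$. Using \eqref{N}, we find
\begin{align*}
\tfrac12\mathcal L(h^2|A|^2)&=h^2|\nabla A|^2+6h\langle\nabla_VA,A\rangle+3|V|^2|A|^2+O(\delta)\\
&=|h\nabla A+\Sigma|^2+O(\delta),
\end{align*}
and $\mathcal Lh\ge|A|^2h+O(\delta)$. Now $G=h^2|A|^2+\ell h$ and $\delta=\ell^2$. Hence $\tilde G=(G-G(z_j))/\ell$ satisfies $\mathcal L\tilde G\ge c'>0$ on a ball of fixed radius. Moreover $\tilde G(z_j)=0$, and $\tilde G\le o(1)$ by \eqref{almostmax}. This contradicts the maximum principle applied to $\tilde G-c''|x|^2$, where $x$ denotes the graph coordinates and $c''>0$ is a small constant.

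\smallskip
\emph{Step 2: the limits of natural blow-ups.}

From now on all base points lie in $B(x_j,3/2)$. By Step~1 and \eqref{normal}, the limit of a natural blow-up is flat, $h$ is harmonic and $|V|\le1$. We record two consequences.

(a) \emph{If $|V|=1$ at the base point, then $h$ is affine.} This is the strong maximum principle for $|V|^2$. The convergence then spreads to all compact subsets of the half-space on which $h$ keeps its sign.

(b) \emph{If the forward gradient line of $h$ from the base point has infinite length and $|V|\ge1/2$ along it, then $B=0$ at the base point.} Indeed, the right-hand side of \eqref{wedge} is $O(\varrho)=o(\delta)$, so $V\wedge Y=0$ in the limit. Thus the gradient lines are straight. Along them $S=\nabla(V/|V|)$ satisfies $S'=-S^2$, and $(\log|V|)'=-\tr S$ because $h$ is harmonic. Hence $|V|(s)\det(I+sS(0))$ is constant. So the polynomial $\det(I+sS(0))$ is bounded for $s\ge0$. Since $S(0)$ is symmetric, it vanishes. Then $B=0$, because $\tr B=0$.

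\smallskip
\emph{Step 3: rigidity at small amplitude.}

Suppose that a natural blow-up converges to a half-space on which $V$ is a non-zero constant vector. Suppose also that $\Lambda=O(a)$ on compact sets, where $\ell\le a=a_j\to0$. We claim that \emph{$A/a$ and $B/a$ converge smoothly to tensors $\hat A$ and $\hat B$ which are affine along the lines parallel to $V$.}

In this step $O(\cdot)$ and $o(\cdot)$ refer to every $C^k$ norm on compact sets. The trace and the Codazzi curl of $A$ are $O(\delta)$, and $\delta\le a^2$. So interior elliptic estimates give $A=O(a)$. By \eqref{N} and the Gauss equation, the trace and the curl of $B$ are $O(a^2)$, whence $B=O(a)$. Thus the limits $\hat A$, $\hat B$ exist. They are trace-free Codazzi tensors, so their components are harmonic. Dividing \eqref{dmu} by $a$ gives $\nabla_V\hat A=0$.

By \eqref{small}, the tensors $Z,E,U$ are $O(\varrho)$ and their covariant derivatives are $O(\varrho a)$. Write $Y^{(k)}=(\nabla_V)^kY=O(a)$. We claim that
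\begin{equation}\label{hier}
\mu Y^{(k)}+\tfrac{k\delta}2\,\Pi Y^{(k-1)}=o(\delta a),\qquad k\ge1 .
\end{equation}
For $k=1$ this is \eqref{muY1}. If it holds for $k$, then $\mu Y^{(k)}=O(\delta a)$, and the transpose of \eqref{dmu} gives
\[
(\nabla_V\mu)Y^{(k)}=-B\mu Y^{(k)}+\tfrac\delta2\Pi Y^{(k)}+E^tY^{(k)}=\tfrac\delta2\Pi Y^{(k)}+o(\delta a).
\]
Since $\nabla\Pi=O(a)$, differentiating \eqref{hier} along $V$ proves it for $k+1$.

In the limit, use Euclidean coordinates $(s,x')$ with $\partial_s=V/|V|$. Let $\xi$ be the component of $\hat B\partial_s$ orthogonal to $\partial_s$, and let $\xi_k=\partial_s^k\xi/k!$. Inserting \eqref{hier} into $\langle\mu Y^{(i+1)},Y^{(k+1)}\rangle=\langle Y^{(i+1)},\mu Y^{(k+1)}\rangle$ and dividing by $\delta a^2$, we obtain
\[
\langle\xi_i,\xi_{k+1}\rangle=\langle\xi_{i+1},\xi_k\rangle,\qquad i,k\ge0 .
\]
At each point, these relations show that $\xi_k\mapsto\xi_{k+1}$ is a well defined symmetric endomorphism $\mathcal T$ of the span of the $\xi_k$. It has the cyclic vector $\xi_0$, so its eigenvalues are real and simple. It is smooth on the open set where the span has maximal dimension.

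Summing the Taylor series gives $\xi(s_0+s,x')=(I-s\mathcal T)^{-1}\xi(s_0,x')$. Thus, on some open set,
\[
\xi(s,x')=q_0(x')+\sum_i\frac{q_i(x')}{s-s_i(x')},
\]
where the $s_i$ are smooth, real and distinct, and the $q_i$ in the sum are smooth and non-zero. Then $\Div\grad\xi$ is rational in $s$, and its coefficient of $(s-s_i)^{-3}$ is $2q_i(1+|\grad s_i|^2)\ne0$. Since $\xi$ is harmonic, the sum is empty. By analyticity, $\partial_s\xi\equiv0$.

For constant vectors $X,X'$ with $X'\perp\partial_s$, the Codazzi equation now gives $\partial_s^2\langle\hat BX,X'\rangle=\partial_X\partial_s\langle\xi,X'\rangle=0$. As $\tr\hat B=0$, we conclude that $\partial_s^2\hat B=0$. This proves the claim.

\smallskip
\emph{Step 4: flatness up to the zero set.}

In Steps~4 and~5 we fix points $y_j\in B(x_j,1)$ with
\begin{equation}\label{yj}
f(y_j)>0,\qquad |\grad f|(y_j)\to1,
\end{equation}
and we work in the natural blow-up at $y_j$. Take ambient normal coordinates $X_1,\dots,X_{m+1}$ at $y_j$ such that $V/|V|=\partial_1$ and $\eta=\partial_{m+1}$ at $y_j$. Put
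\[
\pi=(h,X_2,\dots,X_m),\qquad \theta=|V-\partial_1|+|\eta-\partial_{m+1}| .
\]
We write points of $\R^m$ as $x=(x_1,x')$, so that $\pi(y_j)=e_1=(1,0)$. On bounded sets $|d\theta|\le C\Lambda+o(1)$.

Fix $\theta_0>0$ so small that, where $\theta\le\theta_0$ and for large $j$, $d\pi$ is within $1/100$ of an isometry and $d\pi(V)$ is within $1/100$ of $e_1$. A \emph{section} over a compact convex set $D\ni e_1$ is a continuous map $\Phi:D\to M_j$ with $\pi\circ\Phi=\mathrm{id}$, $\Phi(e_1)=y_j$ and $\theta\circ\Phi\le\theta_0$. We identify $D$ with its image.

Sections are unique and uniformly Lipschitz. Since bounded balls of $M_j$ are compact, sections over a bounded increasing family of convex sets extend to the closure of the union. By the inverse function theorem, a section with $\theta<\theta_0$ extends to a neighbourhood of $D$. By Step~2~(a), for large $j$ there is a section over any given compact convex set $D\subset\{x_1>0\}$ containing $e_1$, and $\theta,\Lambda\to0$ on it.

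We claim that, \emph{for each $R\ge2$ and large $j$, there is a section over the set $\{0\le x_1\le R,\ |x'|\le R\}$, on which $\theta\to0$ and $h\Lambda\to0$ uniformly.}

Let $b=b_j$ be any sequence in $\{x_1=0,\ |x'|\le R\}$. For $0<t\le1$ put
\[
W_t(x)=\frac{x_1}{(t+|x-b|)^{3/2}},\qquad D_t=\{W_t\ge\tau\}.
\]
Here $\tau=\tau(R)>0$ is so small that $D_1$ contains $e_1$, $b+Re_1$ and the ball of radius $1/2$ about $b+e_1$. The $D_t$ are uniformly bounded compact convex subsets of $\{x_1>0\}$, and they grow continuously as $t$ decreases.

Suppose that a section over $D_t$ satisfies
\begin{equation}\label{boot}
h\Lambda W_t\le\sigma .
\end{equation}
For $x\in D_t$ put $q=t+|x-b|$, so that $q^{3/2}\le x_1/\tau$. Integrating along the segment from $x$ to $b+e_1$, we get
\begin{equation}\label{drift}
\theta(x)\le o(1)+C\sigma\int_0^1\frac{(q+s)^{3/2}}{(x_1+s)^2}\,ds\le o(1)+C(R)\,\sigma .
\end{equation}
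Fix any $\sigma>0$ with $C(R)\sigma<\theta_0/2$. We show that, for large $j$, a section satisfying \eqref{boot} exists over every $D_t$.

For $t=1$ this holds with strict inequality. If it fails for some $t$, then by \eqref{drift} and continuity there is $t_j>0$ such that \eqref{boot} holds on $D_{t_j}$, with equality at a point $z_j$. Put $W=W_{t_j}$ and $a_j=(h\Lambda)(z_j)=\sigma/W(z_j)$. Since $\Lambda\to0$ on compact subsets of $\{x_1>0\}$, we have $h(z_j)\to0$. Hence $|z_j-b|\to0$.

By convexity, $D_{t_j}$ contains the cone with vertex $z_j$ over the ball of radius $1/2$ about $b+e_1$. The forward gradient line from $z_j$ stays in this cone for a fixed length. In the natural blow-up at $z_j$ this length tends to infinity. So Steps~1 and~2~(b) give $a_j\to0$, that is, $W(z_j)\to\infty$.

Now write $x=z_j+h(z_j)(\zeta-e_1)$. Since $h(z_j)\le|z_j-b|$, we have
\[
W(x)\ge W(z_j)\,\zeta_1(1+|\zeta-e_1|)^{-3/2}\quad\text{for }\zeta_1>0 .
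\]
Therefore $D_{t_j}$ eventually contains every compact subset of $\{\zeta_1>0\}$. In the natural blow-up at $z_j$, \eqref{boot} gives
\begin{equation}\label{decay}
\Lambda\le a_j\,\zeta_1^{-2}(1+|\zeta-e_1|)^{3/2},\qquad\text{with equality at }\zeta=e_1 .
\end{equation}
Also $a_j\ge\sigma h(z_j)^{1/2}$, which for large $j$ exceeds the scale $f(z_j)=h(z_j)f(y_j)$. So Step~3 applies. The limits $\hat A$, $\hat B$ are affine along the ray from the base point in the direction $V$, and they tend to zero along it by \eqref{decay}. Thus they vanish at the base point. This contradicts the equality in \eqref{decay}.

Letting $t\to0$, we obtain a section over a convex set which contains $e_1$ and the segment $[b,b+Re_1]$. On this set \eqref{drift} holds, and on the segment $h\Lambda\le\sigma h^{1/2}$. The sections corresponding to different points $b$ agree, because all of them are obtained by lifting segments from $e_1$. Since $b_j$ was arbitrary and $\sigma$ arbitrarily small, the claim follows.

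\smallskip
\emph{Step 5: crossing the zero set.}

We claim that \emph{$\Lambda\to0$ uniformly on $B(y_j,R)$ for every $R$.}

Consider the double cones $K_r=\{|x_1|+|x'|\le r\}$, $0<r\le R$. Sections over $K_r$ are now based at the point $\Phi(0)$ found in Step~4, so on $\{x_1\ge0\}$ they agree with the section of Step~4. Fix a small $\sigma>0$ and consider the condition
\begin{equation}\label{boot2}
(r-|x'|)\,\Lambda\le\sigma\quad\text{on }K_r .
\end{equation}
By integration in $x_1$ it implies $\theta\le o(1)+C\sigma<\theta_0$. For each large $j$, a section satisfying \eqref{boot2} exists when $r$ is small.

Suppose that this does not persist up to $r=R$. Then there is $r_j$ for which \eqref{boot2} holds, with equality at a point $z_j=(z_{j,1},z_j')$. Put $w_j=r_j-|z_j'|>0$ and blow up further by the factor $1/w_j$. Lemma~\ref{Lem-compact} applies at all points of the segment $\{|x_1|\le w_j,\ x'=z_j'\}$. Where $|x_1|\le w_j/2$ this follows from \eqref{boot2}, and elsewhere it follows from \eqref{normal}.

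By Step~4, $A$ and $B$ vanish in the limit near the points of the segment with $0<x_1<w_j/2$. By analyticity they vanish along the whole segment. This contradicts the equality at $z_j$. Since $R$ and $\sigma$ are arbitrary, and the image of $K_R$ contains $B(y_j,R/4)$ for large $R$, the claim follows.

\smallskip
\emph{Step 6: conclusion.}

We return to the metric of \eqref{normal}, in which $\Lambda=|A|+|\nabla^2f|$. By Step~1, $|\grad f|(x_j)\to1$. There are zeros $z_j$ of $f$ with $\dist(z_j,x_j)\to0$ and $|\grad f|(z_j)\to1$. Indeed, if $f(x_j)=0$ we take $z_j=x_j$. Otherwise we choose the orientation with $f(x_j)>0$, apply Step~4 with $y_j=x_j$, and take $z_j=\Phi(0)$.

Let $r_j$ be the largest $r\le1$ such that $r\Lambda\le1$ on $\bar B(z_j,r)$. If $r_j\not\to0$, Lemma~\ref{Lem-compact} gives a limit with $f\equiv0$ and $|\grad f|=1$ at the base point, which is absurd. Hence $r_j\to0$, and $r_j\Lambda=1$ at some point of $\bar B(z_j,r_j)$.

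The blow-up of scale $r_j$ converges near $z_j$. Its limit is flat by Step~1, and $h$ is affine with $|V|=1$, as in Step~2~(a). So, for a small fixed $c>0$, there are points $y_j\in B(z_j,r_j)$ which satisfy \eqref{yj} and $f(y_j)=cr_j$. By Step~5, $r_j\Lambda\to0$ uniformly on $\bar B(z_j,r_j)$. This contradiction ends the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor-Ric}]
Let $x_j$ be points of biharmonic hypersurfaces of $N$ with $d(x_j)\ge2j$. By Theorem~\ref{Th-estimate}, $P$ is uniformly bounded on $B(x_j,j)$. Lemma~\ref{Lem-max} gives $H(x_j)\to0$.
\end{proof}

\subsection{Hypersurfaces of the sphere: the proof of Theorem~\ref{Th-sphere}}

The reduction to ordinary differential equations in Step~1 below is known (see \cite{FH,FHY}). We complexify these equations and show that the mean curvature can have no pole.

\begin{proof}[Proof of Theorem~\ref{Th-sphere}]
\emph{Step 1: the equations along a gradient line.}

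Suppose that $f$ is not constant. Then $n\ge2$, because for curves \eqref{T} reads $ff'=0$. By \cite[Theorem~4.1]{BMO}, a biharmonic hypersurface of a sphere with at most two distinct principal curvatures is CMC. So there is a point $p$ where $\grad f\ne0$ and there are at least three distinct principal curvatures.

Put $\kappa=-f/2$, $e=\grad f/|\grad f|$ and $S=\nabla e$. In the sphere $Z=0$ and $E=0$. By \eqref{T}, \eqref{dmu} and \eqref{wedge}, we have $Ae=\kappa e$, $\nabla_ee=0$ and $AS=SA$. On $e^\perp$ the Codazzi and Gauss equations give
\[
\nabla_eA=(\kappa I-A)S,\qquad \nabla_eS=-S^2-\kappa A-I .
\]
Hence $A$ and $S$ are diagonal in a parallel frame along the integral curve of $e$ through $p$. Let $\lambda_a$ and $\omega_a$, $1\le a\le n-1$, be their eigenvalues on $e^\perp$. Then
\begin{gather}
\lambda_a'=(\kappa-\lambda_a)\omega_a,\qquad \omega_a'=-\omega_a^2-\kappa\lambda_a-1,\qquad 3\kappa+\textstyle\sum\lambda_a=0,\label{ode}\\
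\kappa''+\kappa'\textstyle\sum\omega_a=\big(\kappa^2+\sum\lambda_a^2-n\big)\kappa .\label{odeN}
\end{gather}
By \eqref{ode}, $3\kappa'=\sum(\lambda_a-\kappa)\omega_a$. Differentiating once more and using \eqref{odeN}, we obtain $F=0$, where
\[
F=\sum(\lambda_a-\kappa)\omega_a^2-\frac13\sum\omega_a\sum(\lambda_a-\kappa)\omega_a
+\kappa\Big(2\sum\lambda_a^2+3\kappa^2-2n-1\Big).
\]
We regard $F$ as a polynomial in the $\lambda_a,\omega_a$, and we call $F_3$ its cubic part. With $p_i=\sum\omega_a^i$, direct substitution gives
\begin{align}
F_3&=\pm i\big(p_3+\tfrac23p_1p_2\big)&&\text{if }\lambda_a=\pm i\omega_a\text{ for all }a,\label{null}\\
F_3&=-\tfrac19k^2(k+6)\lambda^3&&\text{if all }\omega_a=0\text{ and }(\lambda_a)=(\underbrace{\lambda,\dots,\lambda}_{k},0,\dots,0).\label{wall}
\end{align}

Let $(\gamma,\tau,\nu)$ be a positive orthonormal frame of $\R^3$ which solves
\begin{equation}\label{frenet}
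\gamma'=\tau,\qquad \tau'=-\gamma+\kappa\nu,\qquad \nu'=-\kappa\tau .
\end{equation}
Put $v_a=(\gamma+\omega_a\tau-\lambda_a\nu)(0)\in\R^3\setminus\{0\}$ and $\ell_a=\langle\gamma,v_a\rangle$. By uniqueness for \eqref{ode},
\begin{equation}\label{walls}
\omega_a=\frac{\langle\tau,v_a\rangle}{\ell_a}=\frac{\ell_a'}{\ell_a},\qquad
\lambda_a=-\frac{\langle\nu,v_a\rangle}{\ell_a},\qquad
1+\omega_a^2+\lambda_a^2=\frac{|v_a|^2}{\ell_a^2}.
\end{equation}
Proportional vectors $v_a$ give the same functions $\lambda_a,\omega_a$. By the choice of $p$, the $v_a$ are not all proportional.

All these functions are analytic. Let $\mathcal K$ be the field of meromorphic germs generated over $\Cc$ by the components of $\gamma,\tau,\nu$. Let $\mathcal K_0$ be the subfield generated by the components of $\gamma$. Then $\kappa\in\mathcal K\setminus\Cc$, and $\mathcal K$ is closed under differentiation. We extend $\langle\,,\rangle$ bilinearly.

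\smallskip
\emph{Step 2: the choice of a pole.}

Given a discrete valuation $\ord$ of $\mathcal K$, trivial on $\Cc$, we write $O(1)$ and $o(1)$ for elements of non-negative and of positive order. We claim that there are such a valuation and $\vartheta\in\mathcal K^*$ with
\begin{equation}\label{star}
\ord\kappa<0,\qquad \varphi'/\varphi=\vartheta\,\big(\ord\varphi+o(1)\big)\quad\text{for all }\varphi\in\mathcal K^*,
\end{equation}
and such that either the residue field is $\Cc$, or $\gamma=O(1)$ has a non-constant residue.

Suppose first that $\mathcal K_0$ has transcendence degree one. If $x$ is a non-constant component of $\gamma$, then $\tau=x'\,d\gamma/dx$, and $\langle\tau,\tau\rangle=1$ shows that $x'^2\in\mathcal K_0$. So $\mathcal K$ is the function field of a compact Riemann surface. We take a pole of $\kappa$, a local parameter $y\in\mathcal K$ there, and $\vartheta=y'/y$.

Otherwise $\mathcal K_0$ is the function field of the quadric $Q=\{\langle\gamma,\gamma\rangle=1\}\subset\Cc^3$. We call \emph{walls} the smooth conics $\{\ell_a=0\}\subset Q$.

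The extension $\mathcal K/\mathcal K_0$ is finite. If not, $\mathcal K$ is the function field of $SO(3,\Cc)$, and $F$, expressed through \eqref{walls}, vanishes on this group. Let $\gamma$ tend to a generic point of the wall $\{\ell_1=0\}$, with $\tau\perp v_1$. Then $F\to\infty$ by \eqref{wall}, a contradiction.

Some coefficient of the minimal polynomial of $\kappa$ over $\mathcal K_0$ is non-constant. It has a pole along an irreducible curve $C$ of the smooth projective quadric $\bar Q$. Hence the order of vanishing along $C$ extends to a valuation of $\mathcal K$ with $\ord\kappa<0$. Let $r$ be the least order of the components of $\tau$ and $\nu$.

\emph{The curve $C$ is not the conic at infinity.} Otherwise $\langle\gamma,v\rangle$ has order $-1$ for every $v\ne0$. Define $\ell_v,\omega_v,\lambda_v$ as in \eqref{walls}. Then
\[
\omega_v-\omega_w=-\frac{\langle\nu,v\times w\rangle}{\ell_v\ell_w},\qquad
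\lambda_v-\lambda_w=-\frac{\langle\tau,v\times w\rangle}{\ell_v\ell_w}
\]
have order at least $r+2$. So all the pairs $(\omega_v,\lambda_v)$ have order $r+1$ and the same leading coefficient $(\omega_0,\lambda_0)\ne0$. Since $\ord\kappa<0$, we have $r+1<0$. The last identity in \eqref{walls} then gives $\lambda_0=\pm i\omega_0$. By \eqref{null}, the leading coefficient of $F$ is non-zero, which is false.

Thus $\gamma=O(1)$, and its residue $\gamma_0$ is the generic point of an affine curve $C\subset Q$. Since $\nu=\gamma\times\tau$, the vector $\tau$ has order $r\le0$. Let $\tau_0\perp\gamma_0$ be its leading coefficient.

\emph{The vector $\tau_0$ is not tangent to $C$.} Suppose that it is. If $r=0$, then $C$ is a wall, because $\ord\kappa<0$. For the indices $a$ of this wall, $\lambda_a$ has a pole and $\omega_a=o(\lambda_a)$. For the other indices, $\lambda_a$ and $\omega_a$ are $O(1)$. By \eqref{wall} this contradicts $F=0$.

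If $r<0$, then $\tau_0$ is a null vector, and the leading coefficient of $\nu$ is $\gamma_0\times\tau_0=\pm i\tau_0$. The null directions of $Q$ are those of its rulings, so $C$ is a line $\{\gamma_*+\zeta e_*:\zeta\in\Cc\}$ with $e_*$ null. In particular, $C$ is not a wall. On $C$ the function $\langle e_*,v_a\rangle/\ell_a$ is either zero or of the form $1/(\zeta-\zeta_a)$. The second case occurs for some $a$, because the real vectors orthogonal to $e_*$ form a line. By \eqref{null} and $F=0$, the power sums of these functions satisfy $3p_3+2p_1p_2=0$. But if $\zeta_a$ occurs $k$ times, the left-hand side has a triple pole there with coefficient $3k+2k^2$. This is again a contradiction.

Now let $y$ be a local equation of $C$, and let $x$ be a component of $\gamma$ which is non-constant on $C$. We have just shown that $\ord y'=r$. Therefore $\ord(y'/y)<r\le\ord x'$. The valued field $\mathcal K$ embeds in the field of Puiseux series in $y$ over the algebraic closure of $\Cc(x)$. On $\mathcal K$ differentiation is $x'\partial_x+y'\partial_y$, where $\partial_x$ and $\partial_y$ act termwise. Since $\partial_x$ does not decrease the order, \eqref{star} holds with $\vartheta=y'/y$.

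\smallskip
\emph{Step 3: no valuation as in Step~2 exists.}

By \eqref{star}, $\omega_a=O(\vartheta)$ and $\omega_a'=O(\vartheta^2)$. So \eqref{ode} gives
\begin{equation}\label{kl}
\kappa\lambda_a=-1+O(\vartheta^2)\quad\text{for all }a .
\end{equation}
For some $a$ we have $\ord\lambda_a\le\ord\kappa<0$. Hence $\ord\vartheta<0$ and $\kappa=O(\vartheta)$. We rescale $\ord$ and $\vartheta$ by reciprocal positive constants so that $\ord\vartheta=-1$. Then, by \eqref{star}, $\varphi=\vartheta(L+o(1))$ implies $\varphi'=\vartheta^2(-L+o(1))$, where $L$ denotes the residue of $\varphi/\vartheta$.

Put $\beta_a=\ord\ell_a\in\mathbb Q$ and $q=-\ord\kappa\in(0,1]$. Let $\kappa_0$ be the residue of $\kappa/\vartheta$. We have $\omega_a=\vartheta(\beta_a+o(1))$. In both cases below we shall find that $\lambda_a=\vartheta(L_a+o(1))$ for suitable residues $L_a$. Then \eqref{ode} and \eqref{odeN} give
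\begin{equation}\label{lead}
3\kappa_0+\sum L_a=0,\qquad q(q+1)-q\sum\beta_a=\kappa_0^2+\sum L_a^2 .
\end{equation}

\emph{Case $q=1$.} Here $\kappa_0\ne0$, and $\lambda_a=O(\vartheta)$ by \eqref{kl}. From \eqref{ode} we get
\[
\kappa_0L_a=\beta_a(1-\beta_a),\qquad (\beta_a-1)L_a=\kappa_0\beta_a .
\]
So either $\beta_a=L_a=0$, or $(1-\beta_a)^2=-\kappa_0^2$. The last identity in \eqref{walls} shows that $\beta_a\le1$. Hence all the non-zero $\beta_a$, say $k$ of them, have the same value $\beta<1$. For these indices $L_a=\kappa_0\beta/(\beta-1)$ and $L_a^2=-\beta^2$.

The first equation of \eqref{lead} gives $k\ge1$ and $k\beta=3(1-\beta)$. The second becomes
\[
0=2-k\beta+(1-\beta)^2+k\beta^2=2\beta(2-\beta).
\]
This is impossible, since $\beta\neq0$ and $\beta<1$.

\emph{Case $0<q<1$.} Here $\kappa_0=0$. The frame $(\gamma,\tau,\nu)$ is $O(1)$. Indeed, if its least order were negative, differentiation would lower it by $1$ according to \eqref{star}, and by at most $q$ according to \eqref{frenet}. Let $(\gamma_0,\tau_0,\nu_0)$ be its residue. Put $I=\{a:\langle\gamma_0,v_a\rangle=0\}$ and $k=|I|$. For $a\notin I$ we have $\lambda_a=O(1)$ and $\beta_a=L_a=0$. In particular $k\ge1$.

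Let $a\in I$. Then $\beta_a>0$ and $\beta_a-1=\ord\ell_a'=\ord\langle\tau,v_a\rangle$. If $\langle\tau_0,v_a\rangle\ne0$, it follows that
\[
\beta_a=1,\qquad L_a=-\langle\nu_0,v_a\rangle/\langle\tau_0,v_a\rangle .
\]
If $\langle\tau_0,v_a\rangle=0$, then $v_a$ is proportional to $\nu_0$ and $\ord\lambda_a<-1$. All such indices have the same $\lambda_a$, so these terms could not cancel in $3\kappa+\sum\lambda_a=0$. Hence they do not occur, and \eqref{lead} reads
\begin{equation}\label{lead2}
\sum_{a\in I}L_a=0,\qquad q(q+1-k)=\sum_{a\in I}L_a^2 .
\end{equation}

If the $v_a$, $a\in I$, are all proportional, then all $L_a$ vanish and $q=k-1$ is an integer, which is false. Otherwise $k\ge2$, and these vectors span a real plane with unit normal $\gamma_0$. So $\gamma_0$ is constant and the residue field is $\Cc$. In an orthonormal basis of this plane,
\[
\tau_0=(\cos\psi,\sin\psi),\quad \psi\in\Cc,\qquad v_a=|v_a|(\cos\psi_a,\sin\psi_a),\quad\psi_a\in\R .
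\]
Then $L_a=\pm\tan(\psi-\psi_a)$, with a sign independent of $a$. The imaginary part of $\tan(\psi-\psi_a)$ has the sign of $\operatorname{Im}\psi$. Thus $\sum L_a=0$ forces $\psi$, and all the $L_a$, to be real. Since $q(q+1-k)<0$, this contradicts \eqref{lead2}.
\end{proof}

\subsection{Complete hypersurfaces: the proofs of Theorem~\ref{Th-main} and Proposition~\ref{Prop-example}}

\begin{proof}[Proof of Theorem~\ref{Th-main}]
Part (i) is a special case of Corollary~\ref{Cor-Ric}.

Let $\varepsilon=1$. By Theorem~\ref{Th-estimate}, $P$ and $f$ are bounded. By \eqref{harmonic}, $v=fu$ is a bounded harmonic function. Suppose that $v\not\equiv0$. After the reflection $t\mapsto-t$, if necessary, $c=\sup v$ is positive.

Let $v(z_j)\to c$. On balls of fixed radius about $z_j$ we have $|f|\ge c/2$, so $A$ is bounded there. By Lemma~\ref{Lem-compact} and the strong maximum principle, $v\to c$ uniformly on $B(z_j,r)$, where $r>0$ does not depend on the sequence. Iterating, we see that $v\to c$ uniformly on $B(z_j,R)$ for every $R$.

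For large $j$ we thus have $v\ge c/2$ and $|u|\ge c'=c/(2\sup|f|)$ on $B(z_j,R)$. On this ball the projection to $\s^m$ is a local diffeomorphism which multiplies lengths by at least $c'$. Hence every path of length less than $c'R$ issuing from the projection of $z_j$ can be lifted.

Now $\s^m$ is the union of two geodesic balls with connected intersection. So, if $R$ is large, path lifting gives a global section $\s^m\to B(z_j,R)$. Its image is open and compact, hence equal to $M$. Then $\Div T=v>0$ on a closed manifold, which is impossible.

Therefore $fu\equiv0$, and by analyticity $f\equiv0$ or $u\equiv0$. In the second case $\partial_t$ is a parallel vector field on the complete manifold $M$. So $M=M^{m-1}\times\R$, with $M^{m-1}$ complete and biharmonic in $\s^m$. By Theorem~\ref{Th-sphere}, $f$ is constant. If $f\ne0$, then \eqref{N} gives $|A|^2=m-1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop-example}]
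We use the observation, due to \cite{LMO}, that totally umbilical hypersurfaces of dimension four are biconservative. Indeed, if $A=HI$ and $m=4$, the Codazzi equation gives $\Ric(\eta)^\top=3\grad H$, and \eqref{T} holds.

For a small constant $c>0$ and $r\in\R$, put
\[
\chi=\frac1{1+e^{-r/2}},\qquad H=c\chi,\qquad w=\frac{8(1+H^2)}{3(1-\chi)}-\frac{1-2\chi}6 .
\]
Then $w\ge5/2$, $w'>0$ and $H''+3wH'=4H(1+H^2)$. Let $\varphi>0$ solve $\varphi'=w\varphi$. The metric $g=dr^2+\varphi^2g_{\R^3}$ on $\R^4$ is complete, and its sectional curvature is at most $-w^2\le-6$. Moreover
\begin{equation}\label{exH}
-\Delta H=(4H^2+4)H,\qquad |H|+|\grad H|+|\nabla^2H|=O(c),
\end{equation}
because the eigenvalues of $\nabla^2H$ are $H''$ and $wH'$.

On $\R^4\times\R$ consider the complete metric
\[
\bar g=\psi^2g+dy^2,\qquad \psi=\cosh y-H\sinh y\ge(1-c)\cosh y .
\]
The slices $y=\mathrm{const}$ are totally umbilical, with principal curvature $k=-\psi_y/\psi$. For horizontal $X$ we have $\bar R(X,\partial_y)\partial_y=-X$. Thus the slice $y=0$ has $A=HI$ and $\Ric(\eta,\eta)=-4$. By \eqref{exH} it is proper biharmonic.

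It remains to bound the curvature of $\bar g$. By \eqref{exH} and the formula for a conformal change, every slice has sectional curvature at most $(-6+O(c))\psi^{-2}$. Also $k^2=1-(1-H^2)\psi^{-2}$. By the Gauss equation, horizontal planes have curvature at most $-1$.

On a slice $dk=\psi^{-2}dH$. By the Codazzi equation, the components of $\bar R$ with exactly one vertical entry are $O(c)$. Every plane has an orthonormal basis $X$, $\cos\beta\,X'+\sin\beta\,\partial_y$ with $X,X'$ horizontal and orthonormal. So its curvature is at most $-1+O(c)\le-1/2$.
\end{proof}

\subsection{Local results: the proof of Theorem~\ref{Th-local}}

It suffices to prove that $H$ is constant, since the other assertions then follow from the classification of CMC solutions \cite{OW,FMO}. In case (i) we continue a local solution as far as possible, in the spirit of \cite{FHY}, and then apply our global results.

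\begin{proof}[Proof of Theorem~\ref{Th-local}~{\rm (i)}]
If $u\equiv0$, the conclusion follows from Theorems~\ref{Th-sphere} and~\ref{Th-FHY}, or directly from \eqref{T} when $m=2$. So suppose that $u\not\equiv0$ and that $f$ is non-constant. By analyticity there is an open set on which $f$, $u$ and $\grad f$ do not vanish.

By \cite[Theorem~1.9]{BMOR}, a proper biconservative hypersurface with $u\ne0$ and $\grad H$ principal is locally of the form $(x,\sigma)\mapsto(\phi_{s(\sigma)}(x),t(\sigma))$. Here $\phi_s$ is the parallel family of an isoparametric hypersurface $\phi_0$ of $L^m(\varepsilon)$. Every isoparametric hypersurface is an open part of a complete one (see \cite[Chapter~3]{CR}), so we take $\phi_0$ complete.

Let $J$ be the maximal interval around $0$ free of focal points; it is bounded if $\varepsilon=1$. Let $\Omega(s)$ be the volume density of $\phi_s$, and put $w=d\log\Omega/ds$. The analytic function $\Omega$ is positive on $J$ and vanishes at its finite endpoints.

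Parametrize the profile curve so that $s'=\cos\alpha$ and $t'=\sin\alpha$. Then
\begin{gather}
\alpha'=f-w\sin\alpha,\qquad (\Omega f')'=\Omega\big(|A|^2-(m-1)\varepsilon\sin^2\alpha\big)f,\label{prof}\\
(\alpha'+\tfrac12f)f'+(m-1)\varepsilon f\sin\alpha\cos\alpha=0,\label{profT}
\end{gather}
where $|A|^2=\alpha'^2+|A_{\phi_s}|^2\sin^2\alpha$. We extend $(s,\alpha,f,f')$ to a maximal solution of the analytic system formed by $s'=\cos\alpha$ and \eqref{prof}, with $s\in J$. Equation \eqref{profT} persists by analyticity, so the extended hypersurface is biharmonic.

Suppose that the maximal interval has a finite endpoint $\sigma_*$. We claim that
\begin{equation}\label{end}
\Omega=O(|\sigma-\sigma_*|)\quad\text{and}\quad |f|\not\to\infty\qquad\text{as }\sigma\to\sigma_* .
\end{equation}
The function $s$ has a limit $s_*$. If $s_*\in J$, then \eqref{profT} bounds $f'$ wherever $|f|$ is large. So $f$ is bounded, and by \eqref{prof} the solution extends, a contradiction. Hence $s_*\in\partial J$. This gives the first assertion, and also $|w|\ge c/|\sigma-\sigma_*|$ for some $c>0$.

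Now suppose that $|f|\to\infty$. Reversing $\sigma$, $s$ or $t$ if necessary, we may assume that $\sigma\uparrow\sigma_*$, $s_*=\inf J$ and $f\to+\infty$. Then $w>0$ near $\sigma_*$. Since $|A|^2\ge f^2/m$, the function $\Omega f'$ is eventually increasing and positive, so $f'\to\infty$. By \eqref{profT} and \eqref{prof},
\[
\alpha'=-\big(\tfrac12+o(1)\big)f,\qquad w\sin\alpha=\big(\tfrac32+o(1)\big)f .
\]
Thus, modulo $2\pi$, $\alpha$ eventually lies in $(0,\pi)$ and decreases. Therefore $f$ and $w\sin\alpha$ are integrable near $\sigma_*$, whereas $w$ is not. It follows that $\alpha\to0$ and $s'\to1$. This is incompatible with $s\to\inf J$, and \eqref{end} is proved.

Let $\varepsilon=-1$. We may assume that $f>0$ and $f'>0$ at $\sigma=0$. By \eqref{prof}, $\Omega f'\ge c>0$ for $\sigma\ge0$. By \eqref{end}, the solution exists for all $\sigma\ge0$. Then $d\to\infty$ as $\sigma\to\infty$, while $f$ is positive and increasing. This contradicts Corollary~\ref{Cor-Ric}.

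Let $\varepsilon=1$. By \eqref{harmonic}, $\Omega\,(f\cos\alpha)'$ is constant. If this constant is non-zero, \eqref{end} excludes finite endpoints. The extended hypersurface is then complete, contrary to Theorem~\ref{Th-main}.

So $f\cos\alpha=c_0\ne0$ is constant. Then $s$ is monotone, and
\[
(\Omega\sin\alpha)'=c_0\,\Omega .
\]
Thus the bounded function $\Omega\sin\alpha$ is strictly monotone, and $\Omega$ is integrable. At each end of the maximal interval $\Omega$ has a limit. This limit is zero, by \eqref{end} at a finite end and by integrability at an infinite one. So $\Omega\sin\alpha$ tends to zero at both ends, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th-local}~{\rm (ii)}]
By part (i), we only have to exclude an open set on which $\grad H$ is non-zero and not principal. On such a set $Hu\ne0$, by \eqref{T}. Put
\[
p=-\frac{\grad H}H,\qquad a=|p|^2,\qquad b=\langle p,T\rangle .
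\]
Here $\mu=A+HI$ has trace $4H$, and \eqref{T} reads
\begin{equation}\label{T2}
\mu p=\varepsilon uT .
\end{equation}
In particular, $p$ and $T$ are linearly independent. The Cayley--Hamilton theorem gives
\begin{equation}\label{CH}
\mu T=4HT-\frac{\varepsilon\det\mu}u\,p .
\end{equation}
By \eqref{product}, this says that $d(u+3Ht)=\big(3t-\varepsilon\det\mu/(uH)\big)\,dH$. So, locally, there is a function $\Gamma$ such that
\begin{equation}\label{Gamma}
u+3Ht=\Gamma(H),\qquad \det\mu=\varepsilon u(k-u),\quad k:=\Gamma-H\Gamma' .
\end{equation}
We compute $|A|^2$ from $\det\mu$, and we take the scalar product of \eqref{CH} with $p$:
\begin{equation}\label{Ab}
|A|^2=10H^2-2\varepsilon u(k-u),\qquad 4Hb=\varepsilon u(1-u^2)+(k-u)a .
\end{equation}
Next we apply $\Delta$ to the first equation of \eqref{Gamma}. Using \eqref{N}, \eqref{product} and \eqref{Ab}, we find
\begin{equation}\label{a}
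(k+H^2\Gamma''-u)\,a=6H^2u+(k-2u)|A|^2-\varepsilon(1-u^2)(u+k).
\end{equation}

Fix a level curve of $H$, and let $X$ be its tangent field with $\langle X,T\rangle=1$. By \eqref{Gamma}, $X(u)=-3H\neq0$, so $u$ is a parameter on this curve. By \eqref{Ab} and \eqref{a}, $|A|^2$, $a$ and $b$ are given on it by rational functions of $u$. As $u\to\infty$, these rational functions satisfy
\begin{equation}\label{asym}
|A|^2\sim2\varepsilon u^2,\qquad a\sim3\varepsilon u^2,\qquad Hb\sim-\varepsilon u^3 .
\end{equation}

We now derive a differential equation which is incompatible with \eqref{asym}. Consider the symmetric operator $\Psi=\nabla p+p\otimes p-\varepsilon T\otimes T$. Differentiating \eqref{T2} and using \eqref{product}, we see that
\[
X'\mapsto\mu\nabla_{X'}p-\langle\mu p,X'\rangle p+\varepsilon\langle\mu T,X'\rangle T
\]
is symmetric. Hence $\mu\Psi$ is symmetric, that is, $\Psi$ commutes with $\mu$. By \eqref{N}, $\tr\Psi=2a-|A|^2$. Since $\mu$ is not a multiple of $I$, there is a function $q$ with
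\[
\Psi=\big(a-\tfrac12|A|^2\big)I+q\,(\mu-2HI).
\]
Using $\langle X,p\rangle=0$, $\langle X,\mu p\rangle=\varepsilon u$ and $\langle X,\mu T\rangle=4H$, we obtain
\[
X(a)=2\varepsilon(qu+b),\qquad X(b)=a-\tfrac12|A|^2+2Hq+\varepsilon .
\]
Eliminating $q$ gives
\[
-3H\frac{db}{du}=a-\frac12|A|^2+\varepsilon-\frac1u\Big(3\varepsilon H^2\frac{da}{du}+2Hb\Big).
\]
This holds on an interval, so it is an identity of rational functions of $u$. By \eqref{asym}, its left-hand side is asymptotic to $9\varepsilon u^2$ and its right-hand side to $4\varepsilon u^2$. This contradiction completes the proof.
\end{proof}

\end{document}
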